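\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ex}[theorem]{Example}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{C}P}
\def\id{{\rm id}}
\def\ev{{\rm ev}}
\def\Cont{{\rm Cont}}
\def\tC{\widetilde{\rm Cont}_0}
\def\cM{\mathcal{M}}
\def\cU{\mathcal{U}}
\def\hh{\mathfrak{h}}

\begin{document}

\title[Short loops and the interval topology]{Short loops and the interval topology in contact geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the universal cover of the contactomorphism group of a closed contact manifold. If the manifold is orderable, this group carries the partial order of Eliashberg and Polterovich, and hence the interval topology of Chernov and Nemirovski. We show that this topology need not be Hausdorff. In every odd dimension at least five we construct an orderable closed contact manifold and a loop of contactomorphisms which has infinite order in the fundamental group, but is homotopic to loops with arbitrarily small contact Hamiltonians. It follows that the Eliashberg--Polterovich order need not be closed, and that Shelukhin's pseudo-norm on the universal cover can be degenerate. The loops come from truncating Hamiltonians near a closed set on which they vanish (a similar truncation appears in the work of Rosen and Zhang \cite{RZ} on Chekanov's dichotomy) and rescaling by a Liouville flow. They are detected in the symplectization by a Hopf invariant of holomorphic spheres.
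\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Positive contact isotopies were used by Eliashberg and Polterovich \cite{EP} to order the universal cover $\tC(M,\xi)$ of the identity component of the contactomorphism group. Guided by Lorentzian geometry, Chernov and Nemirovski \cite{CN} turned this order into a topology. It is defined as follows.

\begin{dfn}\label{dfn-order}
Let $(M,\xi=\ker\alpha)$ be a closed connected co-oriented contact manifold, and let $\phi,\psi\in\tC(M,\xi)$. Write $\phi\preceq\psi$ (respectively $\phi\ll\psi$) if $\psi\phi^{-1}$ is represented by an isotopy whose contact Hamiltonian is non-negative (respectively positive). We call $(M,\xi)$ {\it orderable} if $\preceq$ is a partial order. The {\it interval topology} on $\tC(M,\xi)$ is generated by the intervals $\{\chi\,|\,\phi\ll\chi\ll\psi\}$.
\end{dfn}

The same definitions make sense on $\Cont_0(M,\xi)$ and on Legendrian isotopy classes. In a spacetime, the Hausdorff property of the interval topology is equivalent to strong causality. Chernov and Nemirovski raised the problem of whether in contact geometry it follows from orderability alone. Nakamura \cite{Nak} and Allais--Arlove \cite{AA} proved that it does on $\Cont_0(M,\xi)$, provided that this group contains no positive loop at all. On the universal cover their arguments separate elements with different endpoints, but they do not separate two homotopy classes of loops. This leaves the following question.

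\begin{question}\label{q-CN}
Is the interval topology on $\tC(M,\xi)$ Hausdorff for every closed orderable contact manifold?
\end{question}

Our main result gives a negative answer.

\begin{theorem}\label{thm-order}
For every $n\geq 2$ there exist a closed connected orderable contact manifold $(M^{2n+1},\xi)$ and an infinite cyclic subgroup of $\pi_1(\Cont_0(M,\xi))$ which is contained in every interval that contains the identity. In particular, the interval topology on $\tC(M,\xi)$ is not Hausdorff. Moreover, the cone $\{\phi\,|\,\id\preceq\phi\}$ is not closed in the usual topology of $\tC(M,\xi)$.
\end{theorem}

The reason behind Theorem \ref{thm-order} is metric. For $\phi\in\tC(M,\xi)$, Shelukhin \cite{She} defines
\[ ||\phi||_\alpha=\inf\int_0^1\max_M|H_t|\,dt, \]
where the infimum runs over the contact Hamiltonians of the isotopies representing $\phi$. He proves that the induced function on $\Cont_0(M,\xi)$ is a norm. Hence an element with $||\phi||_\alpha=0$ is the class of a loop. On the universal cover $||-||_\alpha$ is only known to be a pseudo-norm (see \cite{She,HS}), and to our knowledge no non-trivial element of norm zero has been found before.

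\begin{dfn}
A class $\gamma\in\pi_1(\Cont_0(M,\xi))$ is called {\it short} if for every $\ep>0$ it is represented by a loop whose contact Hamiltonian satisfies $|H_t|<\ep$ on $M\times[0,1]$.
\end{dfn}

This notion does not depend on $\alpha$, and the short classes form a subgroup. Theorem \ref{thm-order} will be deduced from the following more explicit statement.

\begin{theorem}\label{thm-short}
There exists a four-dimensional Liouville domain $W$, with boundary the lens space $S^3/\Z_3$, which has the following property. Let $V$ be a connected Liouville domain of dimension $2n-2\geq 2$. Suppose that $\partial V$ contains a closed connected co-oriented hypersurface $\Sigma$ whose class in $H_{2n-4}(V;\R)$ is non-zero. Then each of the contact manifolds
\[ \partial(W\times V)\qquad\text{and}\qquad\partial(W\times V)\,\#\,S^*T^{n+1} \]
admits a short class of infinite order.
\end{theorem}

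\begin{ex}\label{ex-V}
For $n=2$ one can take $V$ to be a disc and $\Sigma$ a point. For $n\geq 3$, let $V_0$ be a connected Liouville domain of dimension $2n-4$ with disconnected boundary. Such domains exist in all positive even dimensions by \cite{MNW}. Let $V=V_0\times D^*S^1$, and let $\Sigma$ be the product of one component of $\partial V_0$ with the zero section. Its class is non-zero by the K\"unneth formula.
\end{ex}

\begin{cor}\label{cor-norm}
In every odd dimension at least five there is a closed contact manifold for which the pseudo-norm $||-||_\alpha$ on $\tC(M,\xi)$ is degenerate.
\end{cor}

One step of our construction has a parallel in the work of Rosen and Zhang \cite{RZ}, which builds on that of Usher \cite{Ush14,Ush15}. There the degeneracy of a Hofer type pseudo-metric is read off from the closure of a stabilizer. Elements of this closure are produced by truncating a Hamiltonian near a closed set on which it vanishes. We are interested in the closure of the trivial subgroup of $\tC(M,\xi)$, and we truncate a whole family of Hamiltonians at once. They generate an action of $SU(2)$ that is defined only on the complement of a closed subset of a symplectic four-manifold, and they tend to zero at this subset. The relations of $SU(2)$ are destroyed by the truncation, and what is left over is a two-sphere of symplectomorphisms of $W$. In Section \ref{sec-short} we convert such a sphere into a short class.

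Most of the work is to show that this class is non-trivial. As in Section 7.2 of \cite{RZ}, we lift contact isotopies to the symplectization and truncate them once more. This gives a symplectomorphism of $B\times\widehat V$, where $B\supset W$ is a blow-up of $\CP^2$ at two points. We show that it is not isotopic to the identity by using holomorphic spheres of minimal area. No virtual techniques are needed.

\begin{remark}
Several other ingredients are borrowed. The passage from loops of contactomorphisms to symplectic mapping classes is due to Giroux, see \cite{DU}. Shortening a loop by the Liouville flow is familiar from Hofer's geometry \cite{Pol}, and a related compression is used in \cite{HS}. The relation between compactly supported symplectomorphisms of the symplectization of a lens space and loops of its isometries is studied in \cite{HPW}. The manifold $B$ is a blow-up at the critical size of Lalonde and Pinsonnault \cite{LP}, who found a class of degree two in the rational homotopy of its symplectomorphism group; see also Kronheimer \cite{Kro}. Families of symplectomorphisms are suspended to single ones in \cite{DRE}. Finally, the idea of applying a Hopf invariant to a moduli space of spheres goes back to McDuff \cite{McD87}.
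\end{remark}

\section{Preliminaries and notations}\label{sec-prelim}

We write $I=[0,1]$, and $\{t\}$ is the fractional part of $t$. Hamiltonian vector fields are defined by $i_{X_H}\omega=-dH$. The contact Hamiltonian of a contact vector field $X$ is $\alpha(X)$. The symplectization of $(M,\alpha)$ is $SM=((0,\infty)\times M,d(r\alpha))$. A contact isotopy $\phi_t$ with $\phi_t^*\alpha=e^{g_t}\alpha$ and contact Hamiltonian $H_t$ lifts to the isotopy $(r,m)\mapsto(e^{-g_t(m)}r,\phi_t(m))$, which is generated by $rH_t$.

The completion of a Liouville domain $(W,\lambda)$ is denoted by $\widehat W$. We let $Z_c$ be the time $\log c$ map of the Liouville flow, so that $Z_c^*\lambda=c\lambda$. In a compactly supported isotopy or family, all the supports are required to lie in one compact set.

By a {\it $J$-sphere} we mean a $J$-holomorphic map from $S^2$, taken up to reparametrization. We will only use symplectic forms with integer periods and homology classes of area $1$. Spheres in such a class are simple and cannot bubble. Let $\{J_b\}_{b\in T}$ be a smooth family of almost complex structures, possibly on the fibres of a bundle over $T$. If $w$ is a $J_b$-sphere with linearized operator $D_w$, then varying $b$ gives a linear map $T_bT\to{\rm coker}\,D_w$. We say that $w$ is {\it regular in the family} if this map is onto. The following facts are standard, see Chapter 3 and Appendix C of \cite{MS}.
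\begin{itemize}
\item[(R1)] Regularity is preserved when the family is pulled back by a map which is a submersion at the point in question.
\item[(R2)] Suppose that the family consists of the fibres of a holomorphic submersion $P\to T$ of almost complex manifolds. Then a sphere $w$ in the fibre over $b$ is regular in the family if and only if it is regular in $P$. The same holds in the presence of additional parameters.
\item[(R3)] A real linear Cauchy--Riemann operator on a complex line bundle of degree at least $-1$ over $S^2$ is onto.
\item[(R4)] The simple spheres of a regular family over an oriented manifold form an oriented manifold, compatibly with taking boundaries. A family which is regular over $\partial T$ can be made regular by a small perturbation relative to $\partial T$. It is enough to perturb on an open set met by all the spheres.
\end{itemize}
For (R2), note that the operator on $w^*TP$ preserves the vertical subbundle and induces $\bar\partial$ on the trivial quotient $S^2\times T_bT$. The latter is onto with kernel $T_bT$, and the connecting homomorphism is the map $T_bT\to{\rm coker}\,D_w$ above.

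\section{Short loops of contactomorphisms}\label{sec-short}

In this section $(W,\lambda)$ is any Liouville domain. The input of our construction is the following.

\begin{dfn}\label{dfn-sphere}
An {\it exact sphere} on $W$ is a smooth family of diffeomorphisms $f_{\theta,t}$ and functions $A_{\theta,t}$, where $(\theta,t)\in I^2$, all supported in a compact set $K\subset{\rm int}\,W$. We require that $f_{\theta,t}^*\lambda-\lambda=dA_{\theta,t}$, and that $f_{\theta,t}=\id$ and $A_{\theta,t}=0$ for $(\theta,t)$ near $\partial I^2$.
\end{dfn}

Let $(V,\lambda_V)$ and $\Sigma$ be as in Theorem \ref{thm-short}. Put $N=\partial V$ and $\alpha_N=\lambda_V|_N$. Fix a tubular neighborhood $\Sigma\times I\subset N$ and denote its second coordinate by $\theta$. For $y\in N$ set
\[ k_{y,t}=f_{\theta(y),t}\quad\text{if }y\in\Sigma\times I,\qquad k_{y,t}=\id\quad\text{otherwise}. \]
Choose $c<1$ so that $W^\circ={\rm int}\,Z_c(W)$ contains $K$.

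\begin{lemma}\label{lem-gray}
For some $\ep_1\in(0,1)$ there is a family of diffeomorphisms $\bar\psi^\ep_t$ of $W^\circ\times N$, smooth in $(\ep,t)\in[0,\ep_1]\times I$, supported in $K\times N$ and equal to the identity for $t$ near $0$ and $1$, with the following properties.
\begin{itemize}
\item[(1)] For $\ep>0$, the map $\bar\psi^\ep_t$ is a contactomorphism of $\ker(\ep\lambda+\alpha_N)$. Its conformal factor tends to zero uniformly as $\ep\to0$.
\item[(2)] The contact Hamiltonian of this loop with respect to $\ep\lambda+\alpha_N$ is $\ep h^\ep_t$, where $h^\ep_t$ is smooth in $\ep\in[0,\ep_1]$.
\item[(3)] For each $y\in N$, the function $h^0_t(\cdot,y)$ generates the isotopy $k_{y,t}$ of $(W,d\lambda)$.
\end{itemize}
\end{lemma}

Granting the lemma for the moment, let $(M,\alpha)$ be a closed contact manifold which contains $(W^\circ\times N,\lambda+\alpha_N)$ as an open subset. The map $Z_\ep\times\id$ pulls $\lambda+\alpha_N$ back to $\ep\lambda+\alpha_N$. Therefore
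\begin{equation}\label{eq-psi}
\psi^\ep_t=(Z_\ep\times\id)\circ\bar\psi^\ep_t\circ(Z_\ep\times\id)^{-1},\qquad 0<\ep\leq\ep_1,
\end{equation}
extends by the identity to a loop of contactomorphisms of $M$.

\begin{prop}\label{prop-short}
The class $\gamma\in\pi_1(\Cont_0(M,\xi))$ of the loop \eqref{eq-psi} does not depend on $\ep$, and it is short.
\end{prop}

\begin{proof}
The loops depend smoothly on $\ep>0$, so they are homotopic. By (2), their contact Hamiltonians with respect to $\alpha$ are bounded by $\ep\max|h|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-gray}]
We run Gray's argument and keep track of $\ep$. Let $\Psi_t(x,y)=(k_{y,t}(x),y)$, and let $A_t(x,y)=A_{\theta(y),t}(x)$, extended by zero. Then
\[ \beta_t:=\Psi_t^*\lambda-\lambda=dA_t+\eta_t, \]
where $\eta_t$ vanishes on $TW$ and is supported in $K\times N$. Fix $t$ and drop it from the notation. For $s\in I$ put $\alpha_s=\alpha_N+\ep(\lambda+s\beta)$. We look for a vector field $Y=Y_W+Y_N$ and a function $\mu$ such that
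\begin{equation}\label{eq-gray}
\alpha_s(Y)=-\ep A,\qquad i_Yd\alpha_s+\ep\eta=\mu\alpha_s.
\end{equation}
At each point this is a square linear system for $(Y,\mu)$. The restriction of the second equation to $TW$ is divisible by $\ep$, and we divide it by $\ep$. The resulting system is smooth in $\ep$, and at $\ep=0$ it reads
\[ \alpha_N(Y_N)=0,\qquad i_{Y_N}d\alpha_N=\mu\alpha_N,\qquad i_Y(d\lambda+s\,d\eta)|_{TW}=\mu(\lambda+s\beta)|_{TW}. \]
Evaluating the middle equation on the Reeb vector field gives $\mu=0$, and then $Y_N=0$. Since $d\eta$ vanishes on $TW\times TW$, the last equation gives $Y_W=0$. So the system is invertible at $\ep=0$. For small $\ep$ it therefore has a unique solution near $K\times N$. This solution is smooth in $(\ep,s,t)$, and it vanishes for $\ep=0$, for $t$ near $0$ and $1$, and outside $K\times N$. We extend it by zero.

Equations \eqref{eq-gray} imply $\mathcal L_Y\alpha_s+\partial_s\alpha_s=\mu\alpha_s$. Hence the flow $\Gamma_s$ of $Y$ satisfies $\Gamma_1^*\alpha_1=e^{g}\alpha_0$, where $g$ is smooth in all parameters and vanishes for $\ep=0$. Since $\alpha_1=\Psi_t^*\alpha_0$, the maps $\bar\psi^\ep_t=\Psi_t\circ\Gamma_1$ satisfy (1), and $\bar\psi^0_t=\Psi_t$.

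Let $X^\ep_t$ be the vector field generating $t\mapsto\bar\psi^\ep_t$. As $X^0_t$ is tangent to $W$, the function $(\ep\lambda+\alpha_N)(X^\ep_t)$ vanishes at $\ep=0$. This gives (2). Finally,
\[ i_{X^\ep_t}d(\ep\lambda+\alpha_N)+\ep\,dh^\ep_t=\mu'(\ep\lambda+\alpha_N), \]
where $\mu'=\partial_tg\circ(\bar\psi^\ep_t)^{-1}$ vanishes at $\ep=0$. Restrict this identity to $TW$, divide by $\ep$ and let $\ep\to0$. We get $i_{X^0_t}d\lambda=-dh^0_t$ on $TW$, which is (3).
\end{proof}

\section{A four-dimensional model}\label{sec-model}

\subsection{The domain $W$ and its closed model}\label{ss-model}

Let $G=SU(2)$ act unitarily on $\C^4={\rm Sym}^3\C^2$. Let $C\subset\CP^4$ be the set of points $[v:v_0]$ such that $v\in\C^4$ is the cube of a non-zero vector of $\C^2$. Thus $C$ is the projective cone over the twisted cubic $C\cap\{v_0=0\}$, with its vertex $[0:1]$ removed. Normalize the Fubini--Study form $\omega_{FS}$ so that lines have area $1$, and put
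\[ \rho=\frac{2|v|^2}{|v|^2+|v_0|^2}. \]
The complement of the cubic in $(C,2\omega_{FS})$ is $((0,2)\times Q,d(\rho\,\alpha_Q))$. Here $Q=S^3/\Z_3$ is the link of the vertex in $S^7$, and $\alpha_Q$ is the standard contact form with Reeb period $1$. In other words, $(C,2\omega_{FS})$ is the standard open symplectic disc bundle of degree $3$ over the sphere, with fibres of area $2$. The group $G$ acts on $C$ holomorphically. It preserves $\rho$ and $\alpha_Q$, and it is transitive on the cubic. An element $\zeta$ of its Lie algebra has the Hamiltonian $F_\zeta=\rho\,\alpha_Q(\zeta_Q)$, which extends smoothly over the cubic.

Let $B_0$ be the blow-up of $\CP^2$ at a point, with line class $L$ and exceptional class $E_1$. Let $S$ be the proper transform of a smooth conic through that point. Its class $2L-E_1$ is ample and has square $3$. Choose a K\"ahler form $\omega_0$ Poincar\'e dual to $2[S]$, so that $\omega_0(L)=4$ and $\omega_0(E_1)=2$.

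Biran's decomposition theorem \cite{Bir} states the following. If a smooth complex hypersurface of a closed K\"ahler manifold is Poincar\'e dual to the K\"ahler class, then it is the zero section of a symplectically embedded standard open disc bundle, modeled on its normal bundle, with fibres of area $1$. Applying this to $\omega_0/2$, we regard $(C,2\omega_{FS})$ as an open subset of $(B_0,\omega_0)$ in which the cubic is $S$. This inclusion is not holomorphic, and from now on we only use the complex structure of $C$. We extend $\rho$ by zero to a continuous function on $B_0$.

Fix $p\in S$. Let $\widetilde C$ be the complex blow-up of $C$ at $p$, and let $B\supset\widetilde C$ be the corresponding blow-up of $B_0$. Denote the new exceptional class by $E_2$.

\begin{lemma}\label{lem-form}
There exist $\delta\in(0,1/5)$ and a symplectic form $\omega$ on $B$ which is K\"ahler on $\widetilde C$, equals $\omega_0$ on $\{\rho\leq5\delta\}$, and satisfies
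\[ \omega(L)=4,\qquad\omega(E_1)=2,\qquad\omega(E_2)=1. \]
\end{lemma}

\begin{proof}
Use unitary coordinates $z=v/v_0=(z_1,z')\in\C\times\C^3$ in which $p$ is the point at infinity of the $z_1$-axis. On the blow-up of $\CP^4$ at $p$, add to $\omega_{FS}$ the pull-back of the Fubini--Study form of $\CP^3$ under the projection from $p$. The sum is a K\"ahler form in the class $2[\omega_{FS}]-{\rm PD}(\mathcal E_0)$, where $\mathcal E_0$ is the exceptional divisor. Its potential on $\C^4$ is
\[ u_1(z)=\log(1+|z|^2)+\log(1+|z'|^2), \]
while $2\omega_{FS}$ has the potential $u_0(z)=2\log(1+|z|^2)$.

The dilation $z\mapsto Rz$ extends to the blow-up, so $u_1(Rz)-1$ is the potential of another K\"ahler form in the same class. This potential is smaller than $u_0$ near $0$. For large $R$ it is larger than $u_0$ on $|z|=1$. On the unit ball, replace it by a regularized maximum of the two functions. The result is a K\"ahler form $\tilde\omega$ in the same class which equals $2\omega_{FS}$ near the vertex. Let $\omega$ be $\tilde\omega$ on $\widetilde C$ and $\omega_0$ near $\{\rho=0\}$.

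The vertex has contractible neighborhoods. Hence $2\omega_{FS}-\tilde\omega$ differs from a Thom form of $\mathcal E_0$ by the differential of a form that vanishes near the vertex. It follows that $[\omega]=[\omega_0]-{\rm PD}(E_2)$.
\end{proof}

We define
\[ W=\{\rho\leq4\delta\}, \]
and view it as a subset of both $B_0$ and $B$. The form $\omega_0$ is exact on $B_0\setminus S$, and $H^1(Q;\R)=0$. So $\omega_0$ has a primitive $\lambda$ on $W$ which equals $\rho\,\alpha_Q$ on $\{\rho\geq\delta/2\}$. Thus $(W,\lambda)$ is a Liouville domain. This is the domain of Theorem \ref{thm-short}.

\subsection{Truncation}\label{ss-trunc}

The Hamiltonians $F_\zeta$ tend to zero at the closed set $B_0\setminus C$, and we truncate them there. Let $\chi$ be a smooth function which equals $0$ on $(-\infty,\delta]$ and $1$ on $[2\delta,\infty)$. Let $a\colon I^3\to G$ be a smooth map which sends an open ball, with closure in the interior of $I^3$, diffeomorphically onto $G\setminus\{1\}$, and sends the rest of the cube to $1$. Write $u=(\theta,t,s)\in I^3$ and $\zeta(u)=\partial_sa\cdot a^{-1}$. For fixed $(\theta,t)$, let $s\mapsto\varphi_{(\theta,t,s)}$ be the Hamiltonian isotopy of $B_0$ generated by $\chi(\rho)F_{\zeta(u)}$. Since $G$ preserves $\rho$, we have
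\begin{equation}\label{eq-phi}
\varphi_u=a(u)\ \text{ on }\{\rho\geq2\delta\},\qquad\varphi_u=\id\ \text{ on }\{\rho\leq\delta\}.
\end{equation}

\begin{lemma}\label{lem-sphere}
The maps $f_{\theta,t}=\varphi_{(\theta,t,1)}$ form an exact sphere on $W$, with $K=\{\delta\leq\rho\leq2\delta\}$.
\end{lemma}

\begin{proof}
They are supported in $K$ by \eqref{eq-phi}, because $a(\theta,t,1)=1$. Put $H_s=\chi(\rho)F_{\zeta(u)}$. On $W$ we have $f_{\theta,t}^*\lambda-\lambda=dA_{\theta,t}$, where
\[ A_{\theta,t}=\int_0^1(\lambda(X_{H_s})-H_s)\circ\varphi_{(\theta,t,s)}\,ds. \]
The integrand vanishes outside $K$. For $(\theta,t)$ near $\partial I^2$ we have $H_s=0$.
\end{proof}

We extend each $f_{\theta,t}$ by the identity to a symplectomorphism of $(B,\omega)$.

\subsection{The Hopf class}

Let $\pi\colon\cU\to\cM$ be a smooth oriented $S^2$-bundle, and let $\ev\colon\cU\to\mathcal X$ be a smooth map to a manifold with $H^3(\mathcal X;\R)=0$. Let $x,x'$ be closed two-forms on $\mathcal X$ whose pull-backs integrate to zero over the fibres of $\pi$, and suppose that $x\wedge x'=d\beta$. By the Gysin sequence, we can write $\ev^*x=\pi^*y+d\eta$ with $y$ closed. Define
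\begin{equation}\label{eq-hopf}
\hh=\left[\pi_*\left(\ev^*\beta-\eta\wedge\ev^*x'\right)\right]\in H^1(\cM;\R),
\end{equation}
where $\pi_*$ is integration along the fibres.

\begin{lemma}\label{lem-hopf}
The class $\hh$ is well defined, and it depends on the forms only through the classes $[x]$ and $[x']$. It is natural under pull-back of the bundle and under maps between the targets.
\end{lemma}

\begin{proof}
We omit $\ev^*$. We have $d(\beta-\eta\wedge x')=\pi^*y\wedge x'$. The fibre integral of this form is zero because $\pi_*x'=0$, so the form in \eqref{eq-hopf} is closed.

The map $\pi^*$ is injective on $H^2$ and bijective on $H^1$. Hence another choice of $\eta$ differs from the given one by $\pi^*\mu+dF$, for a one-form $\mu$ and a function $F$. The first term contributes zero and the second an exact form. Another choice of $\beta$ differs by an exact form, since $H^3(\mathcal X;\R)=0$.

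If $x$ is replaced by $x+db$, we can use $\beta+b\wedge x'$ and $\eta+b$, and the integrand is unchanged. If $x'$ is replaced by $x'+db$, we can use $\beta+x\wedge b$. Then the integrand changes by $\pi^*y\wedge b+d(\eta\wedge b)$, whose fibre integral is exact. Naturality follows by pulling back all the choices.
\end{proof}

From now on we consider the class
\[ D=E_1-E_2\in H_2(B;\Z),\qquad\omega(D)=1,\qquad c_1(D)=0. \]
We take $[x]={\rm PD}(L)$ and $[x']={\rm PD}(E_1+E_2)$. Both vanish on $D$, and their product is zero. So every family of spheres of class $D$ in $B$, parametrized by a manifold $\cM$, has a {\it Hopf class} $\hh\in H^1(\cM;\R)$.

\subsection{Holomorphic spheres}

\begin{prop}\label{prop-model}
There exist an $\omega$-tame almost complex structure $J_B$ on $B$ and a smooth family $\{J_u\}_{u\in I^3}$ of $\omega$-tame almost complex structures with the following properties.
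\begin{itemize}
\item[(1)] We have $J_{(\theta,t,s)}=f_{\theta,t}^*J_B$ for $s$ near $1$, and $J_u=J_B$ near the other five faces of $I^3$.
\item[(2)] The parameters $u$ which admit a $J_u$-sphere of class $D$ form an embedded circle $O\subset{\rm int}\,I^3$. For $u\in O$ this sphere is unique, and it is regular in the family. In particular, there are no $J_B$-spheres of class $D$.
\item[(3)] The Hopf class of this circle of spheres satisfies $\int_O\hh=\pm2$.
\end{itemize}
\end{prop}

\begin{proof}
{\it Step 1: the family.} Let $J$ be an $\omega_0$-tame almost complex structure on $B_0$ which agrees with the complex structure of $C$ on $\{\rho\geq2\delta\}$. The exceptional class $E_1$ has the smallest positive area in $B_0$. It is therefore represented by exactly one $J$-sphere $e$, and this sphere is embedded. Indeed, existence holds for generic $J$ by \cite{McD90} and for all $J$ by compactness. Uniqueness and embeddedness follow from positivity of intersections and the adjunction formula. Since $S$ is $J$-holomorphic and $S\cdot E_1=1$, the spheres $e$ and $S$ meet transversally at a single point $p_*$. After replacing $J$ by its pull-back under a suitable $\varphi_u$, we may assume that $p_*\neq p$.

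By \eqref{eq-phi}, each $\varphi_u^*J$ is the complex structure of $C$ on $\{\rho\geq2\delta\}$. So it lifts to an almost complex structure $J_u$ on $B$, which is $\omega$-tame by Lemma \ref{lem-form}. Let $J_B$ be the lift of $J$. Then (1) holds.

\medskip
{\it Step 2: the spheres.} The product almost complex structure on $S\times B_0$ is integrable near the diagonal $\Delta\subset S\times S$. Let $P$ be the blow-up of $S\times B_0$ along $\Delta$. It has holomorphic projections to $S$ and to $B_0$. Its fibre $P_z$ over $z\in S$ is the blow-up of $(B_0,J)$ at $z$. Put $q(u)=a(u)p\in S$. The map $\varphi_u$ lifts to an isomorphism of almost complex manifolds
\[ \Lambda_u\colon(B,J_u)\to P_{q(u)}. \]
Thus our family is the pull-back of $P\to S$ by $q$.

A holomorphic sphere of class $D$ in $P_z$ projects to a $J$-sphere of class $E_1$, so it is the proper transform of $e$. This proper transform has class $D$ exactly when $z=p_*$. Denote it by $w\colon S^2\to P_{p_*}$. The elements of $G$ that send $p$ to $p_*$ form a fibre of the Hopf fibration $G\to S$, and this fibre does not contain $1$. Hence $O=q^{-1}(p_*)$ is a circle, and $q$ is a submersion along it.

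\medskip
{\it Step 3: regularity.} By (R1) and (R2), it suffices to show that $w$ is regular in $P$. We claim that the projection $\varpi\colon P\to B_0$ is a submersion along $w$. This is clear away from the exceptional divisor. Near $p_*$, choose holomorphic coordinates $(z_1,z_2)$ with $S=\{z_2=0\}$ and $e=\{z_1=0\}$. Then $P$ has a chart $(z,z_2,z_3)$ in which
\[ \varpi(z,z_2,z_3)=(z+z_2z_3,\,z_2), \]
and in which $w$ is the curve $\{z=z_3=0\}$. This proves the claim.

We obtain an exact sequence
\[ 0\to\ker d\varpi\to w^*TP\to(\varpi\circ w)^*TB_0\to0. \]
It is compatible with the linearized operators, because $\varpi$ is holomorphic. The kernel is a line bundle of degree $c_1(D)-c_1(E_1)=-1$. The quotient has the invariant subbundle $Te$ of degree $2$, and the normal bundle of $e$ has degree $-1$. By (R3), the operators induced on these three line bundles are onto. So the operator on $w^*TP$ is onto, and (2) is proved.

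\medskip
{\it Step 4: the Hopf class.} Let $\ell,e_1\in H^2(P;\R)$ be the pull-backs of ${\rm PD}(L)$ and ${\rm PD}(E_1)$ from $B_0$, and let $e_2$ be dual to the exceptional divisor of $P$. Let $\sigma$ be an area form on $S$ of total area $1$. The classes $\ell$ and $e_1+e_2$ restrict to $[x]$ and $[x']$ on a fibre. So their product vanishes on the fibre, and by the Leray--Hirsch theorem
\[ \ell\,(e_1+e_2)=[\sigma]\,[b] \]
for some closed two-form $b$ on $P$. The class $e_1-e_2$ restricts to ${\rm PD}(D)$. Therefore
\begin{equation}\label{eq-two}
\int_{S^2}w^*b=\int_P\ell\,(e_1+e_2)(e_1-e_2)=-\int_P\ell\,e_2^2=L\cdot S=2.
\end{equation}
Here $\ell e_1^2=0$ because it is pulled back from a four-manifold, and $-e_2^2$ pushes forward to the class of $\Delta$.

Choose closed forms $\tilde x$ and $\tilde x'$ on $P$ representing $\ell$ and $e_1+e_2$, and write $\tilde x\wedge\tilde x'=\sigma\wedge b+d\tilde\beta$. Pulling back by $a$ a suitably normalized connection form of the Hopf fibration, we get a one-form $\vartheta$ on $I^3$ with $d\vartheta=q^*\sigma$ and $\int_O\vartheta=\pm1$. The maps $\Lambda_u$ define $\Lambda\colon I^3\times B\to P$. By Lemma \ref{lem-hopf}, we may compute $\hh$ in the target $I^3\times B$, using the forms
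\[ \Lambda^*\tilde x,\qquad\Lambda^*\tilde x',\qquad\beta=\Lambda^*\tilde\beta+\vartheta\wedge\Lambda^*b \]
and the map $\ev(u,z)=(u,\Lambda_u^{-1}w(z))$ from $O\times S^2$.

The composition $\Lambda\circ\ev$ factors through the projection to $S^2$. Hence $\eta$ can be chosen as a pull-back from $S^2$. Then $\ev^*\Lambda^*\tilde\beta$ and $\eta\wedge\ev^*\Lambda^*\tilde x'$ are pull-backs of three-forms on $S^2$, and they vanish. By \eqref{eq-two},
\[ \int_O\hh=\pm\int_O\vartheta\cdot\int_{S^2}w^*b=\pm2.\qedhere \]
\end{proof}

\section{Proof of Theorem \ref{thm-short}}\label{sec-proof}

\subsection{Gauge transformations}

Let $f_{\theta,t}$ be the exact sphere of Lemma \ref{lem-sphere}, and define $k_{y,t}$ as in Section \ref{sec-short}. Consider
\[ X=B\times\widehat V,\qquad\Omega_\ep=\omega+\ep^{-1}d\lambda_V\quad(\ep>0). \]
We use coordinates $(r,y)$ on $(0,\infty)\times N\subset\widehat V$, and we set $r=0$ on the rest of $\widehat V$. Fix a smooth function $\kappa$ with $\kappa=0$ on $[0,1/4]$, $\kappa=1$ on $[1/2,\infty)$, and $\kappa'>0$ in between.

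A {\it gauge transformation} is a compactly supported diffeomorphism of $X$ of the form $(x,v)\mapsto(\phi_v(x),v)$, where each $\phi_v$ is a symplectomorphism of $B$. For $m\geq1$, let $\Phi_m$ be the gauge transformation given by
\[ \phi_{(r,y)}=k_{y,\{m\kappa(r)\}}, \]
and by the identity where $r=0$.

\begin{prop}\label{prop-detect}
Let $\Phi$ be joined to $\Phi_m$ by a compactly supported isotopy of gauge transformations. Let $\tau^\ep$ be symplectomorphisms of $(X,\Omega_\ep)$, supported in a fixed compact set, which converge to $\Phi$ in $C^\infty$ as $\ep\to0$. Then, for all sufficiently small $\ep$, there is no compactly supported symplectic isotopy of $(X,\Omega_\ep)$ from $\tau^\ep$ to the identity.
\end{prop}

\begin{proof}
Let $J_V$ be a $d\lambda_V$-compatible almost complex structure on $\widehat V$ which is cylindrical on $\{r\geq1\}$, and put $J_*=J_B\oplus J_V$. Regard $D$ as a class in $X$. There are no $J_*$-spheres of class $D$, by Proposition \ref{prop-model} (2). The same is true for the pull-back of $J_*$ by any compactly supported diffeomorphism, since such a map fixes $D$.

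\medskip
{\it Step 1: an obstruction.} Call a pair $(\ep,J)$ {\it admissible} if $J$ is tamed by $\Omega_\ep$ and equals $J_*$ outside a compact set. Consider a compact family of admissible pairs, all equal to $J_*$ on $\{r\geq R\}$, where $R\geq1$. If one of its spheres meets $\{r>R\}$, then $r$ is constant on this sphere by the maximum principle. The sphere is then $J_*$-holomorphic, so it does not have class $D$. Moreover, the forms $\Omega_\ep$ all have integer periods and $\Omega_\ep(D)=1$. By Gromov compactness, the space of spheres of class $D$ in the family is compact.

Take a smooth loop of admissible pairs for which all the spheres of class $D$ are regular in the family. Since $\dim X=2n+2$ and $c_1(D)=0$, they form a closed oriented manifold $\cM$ of dimension $2n-3$. It carries a universal sphere bundle $\pi\colon\cU\to\cM$ with an evaluation map $\ev\colon\cU\to X$. Projecting to $B$, we get a Hopf class $\hh\in H^1(\cM;\R)$. Choose a closed $(2n-4)$-form $\nu$ on $\widehat V$ with $\int_\Sigma\nu\neq0$, and put $\bar\nu=[\pi_*\ev^*(\omega\wedge\nu)]$. We claim that
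\begin{equation}\label{eq-vanish}
\int_\cM\hh\cup\bar\nu=0.
\end{equation}
Indeed, extend $\ep$ to a positive function on the disc. The space of complex structures tamed by a given linear symplectic form is contractible. So the loop extends to a disc of admissible pairs, equal to $J_*$ on some $\{r\geq R\}$. By (R4), we can make this disc regular by a perturbation in $\{r<R+1\}$. Its moduli space is a compact oriented manifold with boundary $\cM$, and both $\hh$ and $\bar\nu$ extend over it. Stokes' theorem gives \eqref{eq-vanish}.

\medskip
{\it Step 2: a loop.} Suppose that $\ep$ is small and that $\tau^\ep$ is symplectically isotopic to the identity with compact support. We build a loop from four paths.
\begin{itemize}
\item[(i)] For $s\in I$, let $J^s$ be the split structure which equals
\[ J_{(\theta(y),\{m\kappa(r)\},s)}\oplus J_V \]
over the points $(r,y)$ with $y\in\Sigma\times I$, and equals $J_*$ elsewhere. By Proposition \ref{prop-model} (1), this is a smooth path starting at $J_*$, and it agrees with $J_*$ outside a compact set.
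\item[(ii)] The structures $J^1$ and $\Phi_m^*J_*$ agree on the fibres $B\times\{v\}$, and both project to $J_V$. Hence the segment between them consists of almost complex structures with the same two properties. Follow this segment, and continue to $\Phi^*J_*$ along the given isotopy of gauge transformations.
\end{itemize}
Along (i) and (ii) the projection to $\widehat V$ is holomorphic, and the structures on the fibres are $\omega$-tame. By compactness, both paths are tamed by a single form $\Omega_{\ep_0}$. Since $\widehat V$ is exact, every sphere lies in a fibre. Along (ii) each fibre carries the pull-back of $J_B$ by a symplectomorphism isotopic to the identity, so there are no spheres of class $D$.
\begin{itemize}
\item[(iii)] Join $\Phi^*J_*$ to $(\tau^\ep)^*J_*$ by a path which equals $J_*$ outside a fixed compact set and converges in $C^\infty$ to a constant path as $\ep\to0$. For small $\ep$ it is tamed by $\Omega_{\ep_0}$. By Gromov compactness, for small $\ep$ it also has no spheres of class $D$.
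\item[(iv)] Return to $J_*$ by pulling back $J_*$ along the symplectic isotopy. This path is tamed by $\Omega_\ep$ and has no spheres of class $D$.
\end{itemize}
The two endpoints of (iv) are tamed by both $\Omega_{\ep_0}$ and $\Omega_\ep$, and therefore by $\Omega_{\ep'}$ for every $\ep'$ between $\ep$ and $\ep_0$. At these endpoints we insert paths along which only the symplectic form varies. After reparametrization we obtain a smooth loop of admissible pairs.

\medskip
{\it Step 3: the count.} Only the path (i) has spheres of class $D$. For $j=0,\dots,m-1$, consider the part of $I\times\widehat V$ where $y\in\Sigma\times I$ and $j<m\kappa(r)<j+1$. Over this part, the structures on the fibres are pulled back from $\{J_u\}$ by the submersion
\[ (s,r,y)\mapsto(\theta(y),\,m\kappa(r)-j,\,s). \]
By Proposition \ref{prop-model} (2), together with (R1) and (R2), our loop is regular, and $\cM$ consists of $m$ copies of $O\times\Sigma$.

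The orientation of $\cM$ is induced by the orientation of $I\times\widehat V$ and the canonical orientation of the cokernels of the fibrewise operators. The $m$ parts are identified with each other, together with their fibrewise structures, by increasing changes of the variable $r$. So all the copies have the same orientation.

On each copy, $\hh$ is pulled back from $O$. Since $\omega(D)=1$, the class $\bar\nu$ is the pull-back of $[\nu]$ by the map $O\times\Sigma\to\widehat V$, which is homotopic to the projection onto $\Sigma$. By Proposition \ref{prop-model} (3),
\[ \int_\cM\hh\cup\bar\nu=\pm2m\int_\Sigma\nu\neq0. \]
This contradicts \eqref{eq-vanish}.
\end{proof}

\subsection{Fillings}\label{ss-fill}

Let $U_0\subset W\times V\subset X$ be the Liouville domain obtained by rounding the corners of $W\times V$ away from the closure of $W^\circ\times N$. Let $U_1$ be a small closed Weinstein neighborhood of a Lagrangian torus in a Darboux ball of $(X\setminus U_0,\Omega_1)$. We equip it with the Liouville form of a disc cotangent bundle of $T^{n+1}$. Let $U^\#$ be obtained from $U_0\sqcup U_1$ by attaching an abstract Weinstein $1$-handle that joins the two components, away from the closure of $W^\circ\times N$. The two contact manifolds of Theorem \ref{thm-short} are $\partial U_0$ and $\partial U^\#$.

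Let $U$ be either $U_0$ or $U^\#$. Put $M=\partial U$, and let $\alpha$ be the restriction of the Liouville form. Then $(M,\alpha)$ contains $(W^\circ\times N,\lambda+\alpha_N)$, so Proposition \ref{prop-short} gives a short class $\gamma$. The part of $SM$ over $W^\circ\times N$ embeds in $\widehat W\times\widehat V$ by
\begin{equation}\label{eq-cone}
(r,x,y)\mapsto(Z_r(x),(r,y)).
\end{equation}

\begin{lemma}\label{lem-embed}
For small $r_0>0$ there is a symplectic embedding of $\{r<r_0\}\subset SM$ into $(X,\Omega_1)$ which is given by \eqref{eq-cone} over $W^\circ\times N$.
\end{lemma}

\begin{proof}
The Liouville flow embeds $\{r\leq1\}\subset SM$ into $U$, and over $W^\circ\times N$ this embedding is \eqref{eq-cone}. This settles the case $U=U_0$.

For $U=U^\#$, let $l$ be the core arc of the handle. Send $l$ to an embedded arc in $X$ with the same endpoints, whose interior misses $U_0\cup U_1$. This is possible because $X\setminus(U_0\cup U_1)$ is connected. The symplectic linear group is connected, so the given identifications of tangent spaces near the endpoints extend along $l$. By the relative Darboux--Weinstein theorem, the inclusion of $U_0\sqcup U_1$ in $X$ extends to a symplectic embedding of a neighborhood of $U_0\cup l\cup U_1$. This neighborhood contains the core of $U^\#$. Hence it contains $\{r<r_0\}$ for small $r_0$.
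\end{proof}

\subsection{Symplectization}

Let $\phi=\{\phi_t\}$ be a loop of contactomorphisms of $M$ based at the identity, with contact Hamiltonian $H_t$. For $c>0$, let $T_c(\phi)$ be the time-one map of the truncated Hamiltonian
\begin{equation}\label{eq-twist}
\kappa(r/c)\cdot r\,H_{\kappa(r/c)t}
\end{equation}
on $SM$. This Hamiltonian vanishes for $r\leq c/4$, and it generates the lift of $\phi$ for $r\geq c/2$. Since $\phi$ is a loop, $T_c(\phi)$ is supported in
\begin{equation}\label{eq-support}
\{c/4\leq r\leq e^{|g|}c/2\},
\end{equation}
where $|g|$ is the maximum of the absolute values of the conformal factors of the $\phi_t$. The map $T_c(\phi)$ depends smoothly on $c$ and on $\phi$. It is the identity for the constant loop.

\begin{proof}[Proof of Theorem \ref{thm-short}]
Suppose that $\gamma^m=1$ for some $m\geq1$. Then the loop $\phi^\ep_t=\psi^\ep_{\{mt\}}$ is contractible for every $\ep\in(0,\ep_1]$. By Lemma \ref{lem-gray} (1), we may assume that $\ep$ is so small that $e^{|g|}\leq3/2$ for this loop.

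The loop $\phi^\ep$ is supported in $Z_\ep(K)\times N$. By \eqref{eq-support}, for $0<c\leq1/\ep$ the map \eqref{eq-cone} sends the support of $T_c(\phi^\ep)$ into ${\rm int}\,W\times\widehat V$. So these maps extend by the identity to a path of compactly supported symplectomorphisms of $(X,\Omega_1)$. Fix a smooth contraction of $\phi^\ep$. Its conformal factors are bounded. Hence, for small $c$, applying $T_c$ to it gives an isotopy from $T_c(\phi^\ep)$ to the identity with compact support in $\{r<r_0\}$. By Lemma \ref{lem-embed}, this isotopy can be transplanted to $X$. It follows that $T_{1/\ep}(\phi^\ep)$ is joined to the identity by a compactly supported symplectic isotopy of $(X,\Omega_1)$.

Let $\tau^\ep$ be the conjugate of $T_{1/\ep}(\phi^\ep)$ by the symplectomorphism
\[ \id\times Z_\ep\colon(X,\Omega_1)\to(X,\Omega_\ep), \]
where $Z_\ep$ now acts on $\widehat V$. Then $\tau^\ep$ is joined to the identity by a compactly supported symplectic isotopy of $(X,\Omega_\ep)$. We will show that this contradicts Proposition \ref{prop-detect}.

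By \eqref{eq-support}, the support of $\tau^\ep$ lies in the fixed compact set
\[ \{(Z_r(x),(r,y))\,|\,x\in K,\ y\in N,\ 1/4\leq r\leq3/4\}. \]
By \eqref{eq-psi}, \eqref{eq-cone}, \eqref{eq-twist} and Lemma \ref{lem-gray} (2), on $\widehat W\times\widehat V$ the map $\tau^\ep$ is the time-one map of
\[ H^\ep_t(x,r,y)=m\kappa(r)\cdot r\,h^\ep_{\{m\kappa(r)t\}}(Z_r^{-1}(x),y) \]
with respect to $d\lambda+\ep^{-1}d\lambda_V$. Its Hamiltonian vector field is $Y^\ep_W+\ep Y^\ep_V$, where $Y^\ep_W$ and $Y^\ep_V$ are the partial Hamiltonian vector fields of $H^\ep_t$ with respect to $d\lambda$ and $d\lambda_V$. Both are smooth in $\ep\in[0,\ep_1]$. By smooth dependence of flows on parameters, $\tau^\ep$ converges in $C^\infty$ to the time-one map $\Phi$ of $Y^0_W$.

By Lemma \ref{lem-gray} (3), $\Phi$ is the gauge transformation with
\[ \phi_{(r,y)}=Z_r\circ k_{y,\{m\kappa(r)\}}\circ Z_r^{-1}. \]
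This differs from the identity only for $1/4\leq r\leq1/2$. Replacing $Z_r$ by $Z_{r^s}$, $s\in I$, joins $\Phi$ to $\Phi_m$ through gauge transformations supported in $W\times V$. So Proposition \ref{prop-detect} applies, and it gives the desired contradiction. Hence $\gamma$ has infinite order.
\end{proof}

Corollary \ref{cor-norm} follows from Theorem \ref{thm-short} and Example \ref{ex-V}, since $||\gamma||_\alpha=0$ for a short class.

\section{Proof of Theorem \ref{thm-order}}

The relation $\ll$ cannot distinguish a short class from the identity.

\begin{lemma}\label{lem-order}
If $\gamma$ is short and $\id\ll\phi$, then $\id\ll\phi\gamma$.
\end{lemma}

\begin{proof}
Represent $\phi$ by an isotopy $\phi_t$ with contact Hamiltonian $H_t>0$ and conformal factors $g_t$. Represent $\gamma$ by a loop $\psi_t$ with contact Hamiltonian $F_t$. The isotopy $\phi_t\psi_t$ is generated by $H_t+(e^{g_t}F_t)\circ\phi_t^{-1}$. This function is positive once $\max|F_t|$ is small enough.
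\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-order}]
Choose $V$ as in Example \ref{ex-V}, and let $M=\partial U^\#$ be as in Section \ref{ss-fill}. A Liouville domain which contains a closed exact Lagrangian submanifold has non-zero symplectic homology with $\Z_2$ coefficients \cite{Vit}. The boundary of a Liouville domain with non-zero symplectic homology is orderable \cite{CCD}; see also \cite{AM}. The zero section of $U_1$ is an exact Lagrangian torus in $U^\#$, so $M$ is orderable.

Let $\gamma$ be the short class of infinite order given by Theorem \ref{thm-short}. All its powers are short, and they are central in $\tC(M,\xi)$. If $\phi\ll\id\ll\psi$, then Lemma \ref{lem-order} gives $\phi\ll\gamma^j\ll\psi$ for every $j\in\Z$. This proves the first assertion.

Let $R^\ep\in\tC(M,\xi)$ be the Reeb flow at time $\ep>0$. By Lemma \ref{lem-order}, $\id\preceq R^\ep\gamma^{\pm1}$, and these elements converge to $\gamma^{\pm1}$ as $\ep\to0$. If the cone were closed, we would get $\id\preceq\gamma\preceq\id$. Orderability would then force $\gamma=\id$, a contradiction.
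\end{proof}

\begin{remark}
Nakamura \cite{Nak} and Allais--Arlove \cite{AA} measure an element $\phi\in\tC(M,\xi)$ by the order-theoretic quantity $\inf\{\ep>0\,|\,R^{-\ep}\preceq\phi\preceq R^\ep\}$. By Lemma \ref{lem-order} it vanishes on short classes. So this pseudo-norm is also degenerate on the manifolds of Theorem \ref{thm-order}.
\end{remark}

\begin{remark}
Our construction needs the four dimensions of $W$ and at least one more. It does not decide Question \ref{q-CN}, or the non-degeneracy of $||-||_\alpha$ on the universal cover, for contact three-manifolds.
\end{remark}

\end{document}
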